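\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbf{E}}
\newcommand\n{\mathbf{n}}
\newcommand\eps{\varepsilon}
\newcommand\cB{\mathcal{B}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cR{\mathcal{R}}
\newcommand\cF{\mathcal{F}}
\newcommand\cP{\mathcal{P}}
\newcommand\cN{\mathcal{N}}
\newcommand\tL{\tilde L}
\newcommand\tR{\tilde R}
\newcommand\mix{\operatorname{mix}}
\newcommand\fpr{\operatorname{fpr}}
\newcommand\nn[1]{\lvert\!|\!|#1|\!|\!\rvert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

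\begin{document}

\title{Multiple mixing along conjugacy classes in finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $x$ be uniform in a finite group $G$, and let $g$ be drawn from any distribution that is invariant under conjugation and under coprime powers. We determine exactly when the progressions $(x,xg,\dots,xg^{k-1})$ are mixing for all $k$. A power of $g$ may have a large complex character ratio, or it may act on a modular representation as a unipotent with short Jordan blocks; we show that there is no other obstruction. This decides the question for each individual cycle type in the alternating groups, and for each class of cyclic subgroups in the simple groups of Lie type of bounded rank. For uniform $g$ it gives mixing of every length in all quasirandom groups. The proof passes to an ultraproduct and builds the modular representation out of the Host--Kra factors of the left and right translations.
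\end{abstract}

\maketitle

\section{Introduction}

The following notion is due to Gowers \cite{gowers}.

\begin{definition}[Quasirandom group]
A finite group is \emph{$D$-quasirandom} if none of its non-trivial irreducible complex representations has dimension less than $D$.
\end{definition}

When $D$ is large, the pair $(x,xg)$ is mixing for most $g$. Bergelson and Tao \cite{bt} extended this to $(x,xg,gx)$, where the only constraint is that $xg$ and $gx$ are conjugate, and Austin \cite{austin} made their theorem quantitative. The other natural extension, to progressions, was raised in \cite[\S 6]{gowers} and \cite{tao}. For a probability measure $\nu$ on a finite group $G$, put
$$ \mix_k(G,\nu) := \sup_{f_0,\dots,f_{k-1}} \E_{g\sim\nu}\Big|\E_{x\in G}\prod_{i=0}^{k-1} f_i(xg^i) - \prod_{i=0}^{k-1}\E_G f_i\Big|, $$
where the $f_i$ are complex functions bounded by $1$. If this is small, then every set of density $\delta$ contains about $\delta^k|G|$ progressions of step $g$, for most $g$.

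For $k=3$ and uniform $\nu$, mixing was proved by Tao \cite{tao} for $SL_d(\F_q)$, by Peluse \cite{peluse} for other simple groups, and by Bhangale, Harsha and Roy \cite{bhr} for all quasirandom groups. For $k\ge4$, the only published result we know of is Tao's \cite{tao}, which treats $k=4$ in $SL_2(\F_q)$ with $g$ diagonalisable.

We treat all lengths in all finite groups, and we allow $g$ to be confined to a very thin set. Call $\nu$ \emph{rational} if it is invariant under conjugation and under the maps $g\mapsto g^n$ with $n$ coprime to $|G|$. Examples are the uniform measure on $G$, on a cycle type in an alternating group, or on the generators of the conjugates of one cyclic subgroup.

\begin{example}
Mixing can fail already for a pair $(x,xg^n)$, and complex characters detect this. A second failure is invisible to pairs. Let $G=SL_2(\F_p)$, and let $g$ be a random non-trivial unipotent. The non-trivial character ratios of $g^n$ are $O(p^{-1/2})$ for $1\le n<p$. However, $x-2xg+xg^2=0$ as matrices. Hence $f(x):=e^{2\pi i x_{11}/p}$, whose mean is $O(1/p)$, satisfies $f(x)\overline{f(xg)}^2f(xg^2)=1$.
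\end{example}

\begin{definition}[Quasirandom pair]
Let $\nu$ be a rational measure on $G$, and let $D$ be a natural number. The pair $(G,\nu)$ is \emph{$D$-quasirandom} if the following hold for all $1\le n\le D$.
\begin{itemize}
\item[(Q1)] Every non-trivial irreducible complex character $\chi$ obeys $\E_{g\sim\nu}|\chi(g^n)|\le\chi(1)/D$.
\item[(Q2)] For every non-trivial irreducible representation $\pi$ over a finite field, the $\nu$-probability that $(\pi(g)^n-1)^D=0$ is at most $1/D$.
\end{itemize}
\end{definition}

Our main result says that these two conditions characterise multiple mixing.

\begin{theorem}[Criterion for multiple mixing]\label{main}
Let $\nu$ be a rational measure on a finite group $G$.
\begin{itemize}
\item[(i)] For every $k$ and $\eps>0$ there is $D=D(k,\eps)$ such that, if $(G,\nu)$ is $D$-quasirandom, then $\mix_k(G,\nu)\le\eps$.
\item[(ii)] For every $D$ there are $k=k(D)$ and $\eps=\eps(D)>0$ such that, if $\mix_k(G,\nu)\le\eps$, then $(G,\nu)$ is $D$-quasirandom.
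\end{itemize}
\end{theorem}

Say that a sequence of pairs is \emph{mixing of all orders} if $\mix_k\to0$ for each $k$. In the simple groups the criterion can be checked for one class at a time.

\begin{corollary}[Alternating groups]\label{alt}
Let $\nu_N$ be uniform on one cycle type in $A_N$, with $N\to\infty$. The pairs $(A_N,\nu_N)$ are mixing of all orders if and only if, for each fixed $l$, only $o(N)$ points lie in cycles of length at most $l$.
\end{corollary}

\begin{corollary}[Groups of Lie type]\label{lie}
Let $G_j$ be finite simple groups of Lie type of bounded rank, let $a_j\in G_j$, and let $\nu_j$ be uniform on the generators of the conjugates of $\langle a_j\rangle$. The pairs $(G_j,\nu_j)$ are mixing of all orders if and only if the order of the semisimple part of $a_j$ tends to infinity.
\end{corollary}

For uniform steps both conditions follow from Gowers's condition, which answers his question for every length.

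\begin{corollary}[Quasirandom groups]\label{haar}
If $G$ is $D$-quasirandom and $\nu$ is uniform, then $\mix_k(G,\nu)\le c_k(D)$, where $c_k(D)\to0$ as $D\to\infty$.
\end{corollary}

The classification of finite simple groups is used for Corollary \ref{haar}, but not for Theorem \ref{main}. We obtain no effective bounds.

\begin{remark}
Rationality cannot simply be dropped. On the elements of trace $t$ in $SL_2(\F_p)$ one has $x-t\,xg+xg^2=0$, whatever the order of $g$. Likewise the identity $gx+g^{-1}x=xg+xg^{-1}$ in $SL_2(\F_p)$ shows that the theorem of \cite{bt} does not extend verbatim to two-sided progressions.
\end{remark}

As in \cite{bt}, we pass to an ultraproduct and exploit the commuting left and right actions. A failure of mixing appears in a Host--Kra factor \cite{hk} of right translation by $g$. Since $xg^n=(xgx^{-1})^nx$, it also appears on the left. At the lowest order where it occurs, we find one function that is completely structured on both sides (Section \ref{pairs}). An ergodic theorem (Section \ref{ergodic}) turns it into a finitely-valued function that is polynomial along progressions. This becomes single-valued on a finite cover (Section \ref{cover-sec}). The polynomials on the cover form a module that is visible in the finite groups and violates (Q2) (Section \ref{proof-sec}). The corollaries are proved in Section \ref{specific}.

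Several ideas are borrowed. The averaging over coprime powers follows Frantzikinakis, Host and Kra \cite{fhk}. Section \ref{ergodic} is in the spirit of the concatenation theorems of Tao and Ziegler \cite{tz}. Lemma \ref{correct} is a self-correction argument in the style of Rubinfeld and Sudan \cite{rs}, run on a left-right complex as in \cite{dellm}. That linear relations should be the obstruction is suggested by Ledrappier's example \cite{led}, and by the work of Bhangale, Khot and Minzer \cite{bkm} on correlations over a fixed alphabet.

\section{Ultraproducts and seminorms}

Write $R_gf(x):=f(xg)$ and $L_gf(x):=f(gx)$. We identify $\T:=\R/\Z$ with the unit circle when convenient, and write $\|\theta\|$ for the distance from $\theta\in\T$ to $0$.

\begin{lemma}[Mixing for pairs]\label{two}
Suppose that \textup{(Q1)} holds with $D>2$, and put $D':=\log_6(D/2)$. Then $G$ is $D'$-quasirandom. For $1\le n\le D$ and functions $f,f'$ of mean zero,
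$$ \E_{g\sim\nu}|\langle R_{g^n}f,f'\rangle|^2\le(1/D+1/D')\|f\|_2^2\|f'\|_2^2. $$
\end{lemma}

\begin{proof}
Let $\chi\ne1$ have degree $e$. By Dirichlet's theorem, each $g$ has a power $n\le6^e$ with $|\chi(g^n)|\ge e/2$. So (Q1) forces $6^e\ge D/2$.

The operator $\E_g R_{g^n}\otimes\overline{R_{g^n}}$ is the identity on invariant vectors. By Schur's lemma and (Q1) it has norm at most $1/D$ on their complement. The invariant vectors contribute $\E_{y\in G}|\langle R_yf,f'\rangle|^2$, which is at most $\|f\|_2^2\|f'\|_2^2/D'$ by Schur orthogonality.
\end{proof}

For the proof of Theorem \ref{main}(i), let $(G,\nu)$ be an ultraproduct of $D$-quasirandom pairs with $D\to\infty$. We use the terminology of \cite[\S2]{bt}. The variables $x,y$ are distributed according to the uniform Loeb measure, and $g,h$ according to the Loeb measure $\nu$. Products carry their Loeb $\sigma$-algebras, for which Fubini's theorem holds. Every measurable map to a compact metric space is almost everywhere the standard part of an internal map.

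By Lemma \ref{two}, for $f,f'\in L^2(G)$ and $n\ne0$,
\begin{equation}\label{M}
\int f'\,R_{g^n}f=\int f\int f'\quad\text{for almost every }g.
\end{equation}
The same holds with $R_y$ in place of $R_{g^n}$. By inversion, every statement about right translations has a counterpart on the left. We also have the \emph{mirror symmetry}:
\begin{equation}\label{mirror}
(x,g)\mapsto(x,h):=(x,xgx^{-1})\text{ preserves measure, and }xg^n=h^nx.
\end{equation}

A \emph{system} is a probability space with an invertible measure-preserving map $T$, acting on functions by composition. We do not assume ergodicity or separability; a statement about countably many functions can be checked on a separable factor. Put $\Delta_nf:=f\,T^n\bar f$ and $\Delta_\n:=\Delta_{n_1}\cdots\Delta_{n_s}$. For $s\ge1$ define
$$ \nn{f}_s^{2^s}:=\lim_{N\to\infty}\E_{\n\in[N]^s}\int\Delta_\n f,\qquad [f]_s^{2^{s+1}}:=\lim_{N\to\infty}\E_{\n\in[N]^s}\Big|\int\Delta_\n f\Big|^2. $$
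Thus $[f]_s^2=\nn{f\otimes\bar f}_s$. Also $\nn f_s\le[f]_s\le\nn f_{s+1}$, with equality on the right for ergodic systems. We use the following facts from \cite{hk,hkbook}; see \cite[\S\S2--3]{cfh} for non-ergodic systems.
\begin{itemize}
\item[(HK1)] The cube averages $\lim_N\E_{\n\in[N]^s}\int\prod_{\omega\in\{0,1\}^s}T^{\omega\cdot\n}f_\omega$ exist and may be computed one variable at a time. They are symmetric under the isometries of the cube, and are bounded by $\prod_\omega\nn{f_\omega}_s$.
\item[(HK2)] There are factors $\cZ_0\subset\cZ_1\subset\cdots$ such that $\nn f_s=0$ if and only if $\E(f|\cZ_{s-1})=0$. They are compatible with factor maps and with ergodic decomposition. The factor $\cZ_0$ consists of the invariant sets, and $\cZ_s(T)=\cZ_s(T^d)$ for $s,d\ge1$.
\item[(HK3)] In an ergodic system, $\cZ_s$ is an extension of $\cZ_{s-1}$ by a compact abelian group.
\end{itemize}

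\begin{lemma}\label{B}
Each system has a factor $\cB_s$ such that $[f]_s=0$ if and only if $\E(f|\cB_s)=0$. The function $\E(f|\cB_s)$ is unchanged on passing to an extension. We have $\cZ_{s-1}\subset\cB_s\subset\cZ_s$, with equality on the right for ergodic systems. The factor $\cB_s$ contains all $T^n$-invariant sets for $n\ge1$, and is preserved by every transformation commuting with $T$.
\end{lemma}

\begin{proof}
Consider the functions $\int\Psi(\cdot,y)\phi(y)\,dy$, where $Y$ is any system, $\phi\in L^\infty(Y)$, and $\Psi$ is bounded and $\cZ_{s-1}$-measurable on the product with $Y$. They are closed under conjugation, under $T$, and under products (use $Y\times Y'$). So they span $L^2(\cB_s)$ for a factor $\cB_s$, and they lift to extensions.

A function $f$ is orthogonal to all of them exactly when $\nn{f\otimes\phi}_s=0$ for all $Y,\phi$. Since $\nn{f\otimes\phi}_s\le[f]_s[\phi]_s$, and we may take $\phi=\bar f$, this means $[f]_s=0$. The other claims follow from this description; note that $[f]_1=0$ means that $f$ has continuous spectrum.
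\end{proof}

Our goal is the following statement about the ultraproduct.

\begin{theorem}[Uniformity]\label{unif}
Let $s\ge1$, and let $f\in L^\infty(G)$ have mean zero. For almost every $g$ we have $[f]_s=0$ with respect to $T=R_g$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}(i), assuming Theorem \ref{unif}]
If (i) fails, take the ultraproduct of a sequence of counterexamples. Split each function into its mean and a part of mean zero. It then suffices to show that $A(g):=\E_x\prod_if_i(xg^i)$ is infinitesimal for almost every $g$, when the $f_i$ are internal and bounded by $1$ and some $f_l$ has mean zero.

Fix a large standard $w$, and let $W$ be the product of the primes up to $w$. For $n\in\Z/|G|\Z$ put
$$ \theta(n):=\prod_{p\,\mid\,|G|,\ p>w}\frac p{p-1}1_{p\nmid1+Wn}. $$
By rationality, $\E_g|A(g)|^2=\E_g\E_n\theta(n)|A(g^{1+Wn})|^2$. The vertices of a random cube are pairwise independent modulo $p$. So each term in the expansion of $\|\theta-1\|_{U^k}^{2^k}$ is $\pm\prod_p(1+O_k(p^{-2}))$, and the total is $O_k(1/w)$.

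We can therefore replace $\theta$ by $1$ at a cost of $O_k(w^{-2^{-k}})$. Indeed, expand $|A|^2$ as an average over $x,x'$, write $n=t_0+\dots+t_{k-1}$, and multiply $x,x'$ on the right by $g^{-W\sum it_i}$. Then the factors $f_i$ do not depend on $t_i$, and $k$ applications of Cauchy--Schwarz give the bound $\|\theta-1\|_{U^k}$.

Next expand only one factor $A$ in $\E_n|A(g^{1+Wn})|^2$. For $t_0,\dots,t_{k-1}\in[J]$, add $\sum_{i\ne l}t_i$ to $n$, and multiply $x$ on the right by $g^{W(t_l-\sum_{i\ne l}it_i)}$. Then $f_i$ does not depend on $t_i$ for $i\ne l$, and $\bar A$ does not depend on $t_l$. By Cauchy--Schwarz, the $2^k$-th power of the expression is at most the average of $\int\Delta_\n f_l$. Here $n_i=c_i(t_i-t_i')$, with fixed non-zero integers $c_i$. By Theorem \ref{unif}, this average tends to zero as $J\to\infty$, for almost every $g$. Now let $w\to\infty$.
\end{proof}

\section{An ergodic theorem}\label{ergodic}

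Let $\cB$ be a factor containing the $T$-invariant sets. An \emph{eigenfunction over $\cB$} is a function $u$ with $|u|=1$ such that $Tu/u$ is $\cB$-measurable. Then $\phi:=\E(u|\cB)/u$ is $T$-invariant. Conditioning $\E(u|\cB)=\phi u$ on $\cB$ gives $\phi=\phi^2$. Hence
\begin{equation}\label{dich}
\E(u|\cB)=1_Au\quad\text{for a $T$-invariant set }A.
\end{equation}
For any unimodular $u,v$, let $[u\sim v]$ be the set where $|\E(u\bar v|\cB)|=1$. This is the largest set in $\cB$ on which $u\bar v$ is $\cB$-measurable. On it, $\E(f\bar u|\cB)u=\E(f\bar v|\cB)v$. At almost every point, $\sim$ is an equivalence relation on any given countable family. If $u,v$ are eigenfunctions, then $[u\sim v]$ is invariant and $\E(u\bar v|\cB)$ vanishes off it.

\begin{lemma}[Expansion]\label{expand}
Let $f$ be a bounded $\cB_{s+1}$-measurable function on a separable system $Y$. There is a separable system $N$ with the following property. On $Y\times N$ there are eigenfunctions $u_j$ over $\cB_s$ and invariant sets $A_j$, with $\E(u_j\bar u_l|\cB_s)=0$ on $A_j\cap A_l$ for $j\ne l$, such that the functions $F_j:=1_{A_j}\E(f\bar u_j|\cB_s)u_j$ are $\cZ_{s+1}$-measurable and
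$$ f=\sum_jF_j,\qquad\sum_j|F_j|^2=\E(|f|^2|\cB_s). $$
\end{lemma}

\begin{proof}
Suppose that $F$ is bounded and $[F]_{s+1}>0$. We claim that, on the product with some ergodic system $N_1$, the function $F\otimes1$ correlates with an eigenfunction over $\cB_s$.

Decomposing the second factor in $\nn{F\otimes\bar F}_{s+1}$ gives an ergodic $N_1$ and a bounded $\phi$ with $\nn{F\otimes\phi}_{s+1}>0$. This is a seminorm of $\phi$, bounded by $\|F\|_\infty[\phi]_{s+1}$. So we may take $\phi$ to be $\cZ_{s+1}$-measurable. By (HK3) and approximation, we may take it to be an eigenfunction over $\cZ_s(N_1)=\cB_s(N_1)$. Now apply (HK3) on each ergodic component of the product. Choose the resulting eigenfunctions measurably, by von Neumann's selection theorem, with non-negative correlations. This gives an eigenfunction $v$ over $\cZ_{s-1}$ with $\int(F\otimes\phi)\bar v>0$. Then $v\bar\phi$ proves the claim.

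Choose $N$ to maximise the norm of the projection of $f$ to the closed span of the eigenfunctions over $\cB_s(Y\times N)$. A countable product attains the maximum. Since the eigenfunctions form a group, the projection is a conditional expectation, and the remainder $F$ is bounded. If $F\ne0$, then $F$ correlates with $f$, so $[F]_{s+1}>0$, and the claim contradicts maximality.

Thus $f$ lies in the closed span of some eigenfunctions $u_1,u_2,\dots$. Let $A_j$ be the set where $u_j$ is equivalent to no earlier $u_l$. The spaces $L^2(\cB_s)1_{A_j}u_j$ are orthogonal and their sum contains every $u_l$, which gives the two identities. Finally, apply \eqref{dich} over $\cZ_{s+1}$ to $u_j$. Since $f$ is $\cZ_{s+1}$-measurable, $F_j$ vanishes off the set where $u_j$ is $\cZ_{s+1}$-measurable.
\end{proof}

A sequence in an abelian group is \emph{polynomial of degree $\le t$} if its differences of order $t+1$ vanish. A sequence of $m$-element multisets \emph{splits} (with degree $t$) if it is the union of $m$ such sequences. By Weyl's theorem, a polynomial sequence in $\T$ is either periodic or equidistributed on every progression. In particular, it is periodic if it takes some value with positive density.

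If $V$ is a measurable function whose values are $m$-element multisets in $\T$, its \emph{intensity} is the measure $\int\sum_{z\in V(x)}\delta_z\,dx$.

\begin{theorem}\label{ergo}
Let $(X,S)$ be a system, and let $f$ be a non-zero bounded $\cB_{s+1}(S)$-measurable function of mean zero. Call a transformation $T$ commuting with $S$ \emph{admissible} if
\begin{itemize}
\item[(a)] $f$ is $\cB_{s+1}(T)$-measurable;
\item[(b)] the $\sigma$-algebra $\mathcal A$ generated by the $T^nf$ is independent of $\cB_s(S)$;
\item[(c)] the $\sigma$-algebra $\mathcal A'$ generated by the $S^nf$ is independent of $\cB_s(T)$.
\end{itemize}
Suppose that an admissible $T$ exists. Then there is a measurable function $V$ from $X$ to the $m$-element multisets in $\T$, for some $m\ge1$, whose intensity has no atoms and which has the following property. For every admissible $T$ there is $d\ge1$ such that $n\mapsto V(T^{dn}x)$ splits with degree $s+2$ for almost every $x$.
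\end{theorem}

\begin{proof}
\emph{Step 1: an extension.} Apply Lemma \ref{expand} to $(\mathcal A,T)$ to get $N,u_j,A_j,F_j$. Apply it to $(\mathcal A',S)$ to get $N',v_k,A'_k,F'_k$; these data are chosen once, without reference to $T$.

Extend $X$ to $X\times N^\Z\times(N')^\Z$. Here $T$ acts on each copy of $N$ and shifts the copies of $N'$, while $S$ acts on each copy of $N'$ and shifts the copies of $N$. Let $\cR$ be generated by $\mathcal A$ and the zeroth copy of $N$. In this system, or any further extension, write $\cB_S:=\cB_s(S)$, $\cB_T:=\cB_s(T)$ and $\cB:=\cB_S\vee\cB_T$.

For $F\in L^\infty(\mathcal A)$ and $\phi\in L^\infty(N)$, we have $[F\otimes\phi]_s=[F]_s|\int\phi|$ with respect to $S$. So by (b),
\begin{equation}\label{indep}
\cR\text{ is independent of }\cB_S.
\end{equation}
Let $F\in L^\infty(\cR)$ satisfy $[F]_s=0$ with respect to $T$, and let $\psi\in L^\infty(\cB_S)$. By \eqref{indep}, the integrals defining $[F\psi]_s$ factorise, so $[F\psi]_s=0$ as well. Hence $F$ is orthogonal to $\cB$. It follows that
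\begin{equation}\label{RI}
\E(F|\cB)=\E(F|\cB_s(\cR,T))\quad\text{for }F\in L^2(\cR).
\end{equation}
The same holds with $S$ and $T$ exchanged. So both expansions of $f$ keep all their stated properties when the conditional expectations are taken over $\cB$.

\emph{Step 2: the two expansions coincide.} Let $\cB^1$ denote $\cB$ for the system just built. Let $\mathcal U$ be the countable family of the functions $S^iu_j$. These are $T$-eigenfunctions over $\cB^1$. Their division into $\sim$-classes at each point is $T$-invariant and $S$-equivariant.

Extend the system by giving each class an independent uniform label in $[0,1]$. We thus acquire functions $\ell_u$ for $u\in\mathcal U$, and we extend the transformations by $T\ell_u=\ell_u$ and $S\ell_u=\ell_{Su}$. From now on $\cB$ and $\sim$ refer to this extension. Each $\ell_u$ is $\cB$-measurable.

Fix $k$, and put $p_u:=\E(v_k\bar u|\cB^1)u\bar v_k$. This depends only on the class of $u$, and $\sum|p_u|^2\le1$, the sum being over classes. Since $v_k$ is an $S$-eigenfunction, $Sp_u=p_{Su}$. Since $f=\sum F_j$, some $p_u$ is non-zero at almost every point where $F'_k\ne0$.

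Wherever some $p_u$ is non-zero, select the class of least label among those maximising $|p_u|$, and let $p$ be the corresponding value $p_u$. The function $p$ is $S$-invariant, and the event that $u$ is selected lies in $\cB$. On this event $u\bar v_k=p/\E(v_k\bar u|\cB^1)$ is $\cB$-measurable, so $u\sim v_k$. There we have
$$ \E(f\bar v_k|\cB)v_k=\E(f\bar u|\cB)u=\sum_j1_{[u_j\sim u]}F_j, $$
and at most one term on the right is non-zero.

Let $M_{jk}$ be the part of $[u_j\sim v_k]$ where $F_j$ and $F'_k$ are both non-zero. We have shown that, for each $k$, the sets $M_{jk}$ partition $\{F'_k\ne0\}$, and that $F_j=F'_k$ on $M_{jk}$. For fixed $j$ these sets are disjoint, because the $v_k$ are conditionally orthogonal. Since $\sum|F_j|^2=\E(|f|^2|\cB)=\sum|F'_k|^2$, they also partition $\{F_j\ne0\}$.

\emph{Step 3: the function $V$.} The multiset of the non-zero $|F_j|$ is $\cR$-measurable. It equals the multiset of the non-zero $|F'_k|$, which is $\cB_S$-measurable. By \eqref{indep} it is constant. Let $\rho$ be its largest element and $m$ the multiplicity of $\rho$. Put $z_j:=\rho^{-1}F_j1_{|F_j|=\rho}$, and let $V$ be the multiset of the non-zero $z_j$.

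This description makes $V$ a function on $X\times N$. The description in terms of the $F'_k$ makes it a function on $X\times N'$ that does not depend on $T$. So $V$ is a function on $X$ that does not depend on $T$.

On $M_{jk}$ we have $T^nu_j\sim u_j\sim v_k$, and therefore
$$ T^nF_j=W_{k,n}:=\sum_l1_{[v_k\sim T^nv_l]}\,T^nF'_l. $$
Indeed, the $l$-th term is non-zero at $x\in M_{jk}$ exactly when $T^nx\in M_{jl}$. The sets $[v_k\sim T^nv_l]\cap T^{-n}A'_l$ are $S$-invariant and disjoint in $l$. So $W_{k,n}$ is a $\cB_S$-measurable function times an $S$-eigenfunction over $\cB_S$.

\emph{Step 4: polynomiality.} Consider the random measure $\sum_{j:z_j\ne0}\delta_{(T^nz_j)_{n\in\Z}}$ on the space of sequences, and let $\lambda$ be its expectation. The random measure is $\cR$-measurable, so $\lambda$ is also its conditional expectation given $\cB_S$.

Compute the latter using the $W_{k,n}$. Given $\cB_S$, each of the $m$ sequences has a deterministic support $\Sigma\subset\Z$. By \eqref{dich}, its conditional Fourier coefficients all have modulus $0$ or $1$. So its conditional law is Haar measure on a coset of a closed subgroup of $\T^\Sigma$. Thus $\lambda$ is a sum of $m$ such measures.

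In particular only finitely many supports occur, and by Poincar\'e recurrence each is periodic. Keep only the times that are multiples of a common period. Then $\lambda$ becomes a shift-invariant measure on $\T^\Z$, which is again a sum of $m$ Haar measures of cosets.

Two such Haar measures are mutually singular unless the subgroups are commensurable. Grouping them by commensurability writes $\lambda=\sum\lambda_\alpha$, where the shift permutes the $\lambda_\alpha$. Let $H_\alpha$ be the group of translations preserving $\lambda_\alpha$. It contains the intersection of the subgroups in the class $\alpha$, so $\lambda_\alpha$ is carried by finitely many cosets of $H_\alpha$. Hence $\lambda$ is a positive combination of the mutually singular Haar measures of finitely many cosets $C$. Each $C$ is invariant under a fixed power of the shift, corresponding to $T^q$, say.

Fix $C$. A multiple of its Haar measure is the sum over $j$ of the laws of the sequences $z_j$ on certain $T^q$-invariant sets $B_j\subset\{z_j\ne0\}$. Each $1_{B_j}z_j$ is $\cZ_{s+1}(T^q)$-measurable, and they are not all zero. So $\sum_j\nn{1_{B_j}z_j}_{s+2}^{2^{s+2}}>0$ with respect to $T^q$.

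Consequently there is $\n\in(q\Z_{>0})^{s+2}$ such that the character $\Delta_\n$ of the zeroth coordinate has non-zero mean on $C$. A character with non-zero mean on a coset is constant on it. Since $C$ is invariant, one further difference $\Delta_q$ makes it equal to $1$. Let $d$ be a common multiple of all the steps that arise. The polynomial $(X^d-1)^{s+3}$ is divisible by $(X^q-1)\prod_i(X^{n_i}-1)$. So $n\mapsto z_j(T^{dn}x)$ is polynomial of degree $\le s+2$ for almost every $x$ with $z_j(x)\ne0$.

\emph{Step 5: no atoms.} Suppose that $z_j$ equals a constant $c\ne0$ on a set of positive measure. By the ergodic theorem, the polynomials through almost all of these points take the value $c$ with positive density, and so are periodic. Then $z_j=c$ on a set of positive measure that is invariant under a power of $T$. On this set $u_j$ is $\cB_T$-measurable. So there $F_j=\E(f|\cB_T)$, which vanishes by (c). This is a contradiction.
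\end{proof}

\section{Ultra quasirandom pairs}\label{pairs}

We prove Theorem \ref{unif} by induction on $s$. The case $s=1$ follows from \eqref{M}. Assume it for some $s\ge1$. Then any countable family of functions on $G$ generates a $\sigma$-algebra independent of $\cB_s(R_g)$ and of $\cB_s(L_g)$, for almost every $g$.

It suffices to show that every real $F\in L^\infty(G)$ of mean zero has $\nn F_{s+1}=0$ with respect to almost every $R_g$. Indeed, if $f$ is real of mean zero, then $fL_yf$ has mean zero for almost every $y$, and
$$ [f]_{s+1}^{2^{s+2}}=\int\nn{fL_yf}_{s+1}^{2^{s+1}}\,dy. $$
We suppose that some such $F$ fails, and work towards a contradiction.

\begin{proposition}\label{multi}
There are a multiset-valued function $V$ on $G$ whose intensity has no atoms, an integer $d\ge1$, and a set $E_0$ with $\nu(E_0)>0$, such that for each $g\in E_0$ the sequence $V(xg^{dn})$ splits with degree $s+2$ for almost every $x$.
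\end{proposition}

\begin{proof}
For bounded real functions indexed by $\omega\in\{0,1\}^{s+1}$, put
$$ \Lambda((F_\omega)):=\lim_{N\to\infty}\E_{\n\in[N]^{s+1}}\iint\prod_\omega F_\omega(xg^{\omega\cdot\n})\,dx\,d\nu(g). $$
By \eqref{mirror}, this is also the average of the cube averages for $L_h$. So $\Lambda$ is unchanged when all its arguments are translated by the same element, on either side.

If one argument is constant, then $\Lambda=\prod\int F_\omega$. To see this, let $\omega$ be adjacent to a vertex carrying a constant, and average last in the direction of the edge joining them. By (HK1), the cube average for $R_g$ is $O(\nn{F_\omega}_s)$. By the inductive hypothesis we may replace $F_\omega$ by its mean, and we continue through the cube. Cauchy--Schwarz now gives
\begin{equation}\label{bound}
|\Lambda((F_\omega))|\le\prod_\omega\|F_\omega\|_2.
\end{equation}
So $\Lambda$ extends to the real Hilbert space $\mathcal H$ of functions of mean zero, and by assumption it is non-zero there.

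Let $S$ be any left or right translation, and let $P$ be the conditional expectation onto $\cB_{s+1}(S)$. On a separable $S$-invariant factor, $\Lambda$ is integration against an $S$-invariant joining in which any $2^{s+1}-1$ coordinates are independent. Suppose that $PF_{\omega'}=0$, and let $\omega\ne\omega'$. The product of all the functions other than $F_\omega$ has $[\,\cdot\,]_{s+1}=0$ in this joining, since the defining integrals factorise. By Lemma \ref{B} it is orthogonal to $PF_\omega$. It follows that \emph{$P$ can be moved from any argument of $\Lambda$ to any other.}

By symmetry, $\Lambda$ has the same kernel in each argument. The kernel is preserved by each $P$, and hence so is its orthogonal complement $\mathcal H_1$. The projections $P$ commute on $\mathcal H_1$. Indeed, displaying three of the arguments,
\begin{align*}
\Lambda(PP'F_1,F_2,F_3)&=\Lambda(F_1,PF_2,P'F_3)\\
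&=\Lambda(PF_1,F_2,P'F_3)=\Lambda(P'PF_1,F_2,F_3).
\end{align*}
Choose a unit vector $F\in\mathcal H_1$ with $\delta:=\Lambda(F,\dots,F)>0$. Let $\Pi_i$ be a finite partition of the identity in the Boolean algebra generated by the $P$. By \eqref{bound},
$$ \delta=\sum_i\Lambda(\Pi_iF,\dots,\Pi_iF)\le\max_i\|\Pi_iF\|_2^2. $$
So the measure $\Pi\mapsto\|\Pi F\|_2^2$ on the Stone space of this algebra has an atom. The limit of $\Pi F$ along that ultrafilter is a non-zero $f_1\in\mathcal H_1$ with $Pf_1\in\{0,f_1\}$ for every $P$.

Since $f_1$ is not in the kernel of $\Lambda$, and $\cZ_s\subset\cB_{s+1}$, the set of $g$ for which $f_1$ is $\cB_{s+1}(R_g)$-measurable is not null. Neither is the corresponding set of $h$ for $L_h$. The same is true of the bounded function $f:=\arctan f_1-\int\arctan f_1$.

For each $g$, the functions $R_{g^n}f$ are jointly independent of $\cB_s(L_h)$ for almost every $h$. This is a measurable condition on $(g,h)$, as it says that countably many seminorms vanish. By Fubini's theorem we can choose $h$ for which it holds for almost every $g$, and for which $f$ is $\cB_{s+1}(L_h)$-measurable.

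Put $S:=L_h$. Then $T=R_g$ is admissible for a non-null set of $g$, and Theorem \ref{ergo} gives $V$. For each $d$, the set of $g$ for which $V(xg^{dn})$ almost always splits is measurable. One of these sets has positive measure.
\end{proof}

\section{Passing to a finite cover}\label{cover-sec}

We need two elementary lemmas.

\begin{lemma}[Splitting]\label{split}
Let $W(l,n)$, for $(l,n)\in\Z^2$, be $m$-element multisets in a vector space over $\Q$. Suppose that $W$ splits with degree $t$ along every row, and along infinitely many columns. Then $W$ is the union of $m$ polynomials in $(l,n)$, of degree $\le t$ in each variable.
\end{lemma}

\begin{proof}
Let row $n$ be the union of the polynomials $p_{n,i}(l)$. In a column $l$ that splits, the $i$-th polynomial interpolates the values $p_{n,\sigma_n(i)}(l)$ for $n=0,\dots,t$, where $\sigma_0,\dots,\sigma_t$ are permutations. The same permutations occur for infinitely many $l$. Interpolation in $n$ then gives polynomials $P_i(l,n)$. In any given row, the $P_i(l,n)$ are a rearrangement of the $p_{n,i}(l)$ for infinitely many $l$. One rearrangement occurs infinitely often, and hence for all $l$.
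\end{proof}

\begin{lemma}[Equidistribution]\label{gap}
Let $W$ be a measurable function on a system, with values in the $m$-element multisets in $\T$. Suppose that $W$ splits along almost every orbit, and is independent of the $T^n$-invariant sets for each $n\ge1$. Then its intensity is the sum of $m'$ unit point masses and $m-m'$ copies of Lebesgue measure, for some $m'$.
\end{lemma}

\begin{proof}
For almost every $x$ and all $n$, the averages of $W$ along the $T^n$-orbit of $x$ converge to the intensity. Fix such an $x$, take $n$ to be a common period of the periodic polynomials through it, and apply Weyl's theorem.
\end{proof}

The independence hypothesis holds for almost every translation, by \eqref{M}.

\begin{proposition}\label{cover}
There are standard $m,d,r\ge1$, an internal set $E$ with $\nu(E)>0$, and internal families of permutations $\tL_h,\tR_g$ \textup($g,h\in E$\textup) of $\tilde X:=G\times[m]$, lying over $x\mapsto h^dx$ and $x\mapsto xg^d$, with the following properties.
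\begin{itemize}
\item[(i)] For all $g,h\in E$, the maps $\tL_h$ and $\tR_g$ commute almost everywhere.
\item[(ii)] For almost every $(x,g)$ with $g\in E$, the element $h=xgx^{-1}$ lies in $E$, and $\tR_g^n(x,i)=\tL_h^n(x,i)$ for all $n,i$.
\item[(iii)] For $F,F'\in L^2(\tilde X)$ and $j\ge1$, we have $\int F'\,\tR_g^jF=\int F\int F'$ for almost every $g\in E$. The same holds for $\tL_h$.
\item[(iv)] There is a non-constant $\xi:\tilde X\to\T$ with $(1-\tL_h)^r\xi=0$ almost everywhere, for every $h\in E$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $V,d,E_0$ from Proposition \ref{multi}, and put $t:=s+2$. Let $\bar V$ be the image of $V$ in $\R/\Q$.

Fix any $h$, and consider the set of $x$ for which $\bar V(h^{dn}x)$ splits with degree $t$. By Poincar\'e recurrence and Lemma \ref{split}, it is invariant under $R_{g^d}$ for each $g\in E_0$. By \eqref{M} it is null or conull. Let $E_L$ be the set of $h$ for which it is conull. By \eqref{mirror}, $\nu(E_L)>0$.

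We can therefore repeat the argument with the sides exchanged, obtaining a set $E_R\supset E_0$. By \eqref{mirror}, $1_{E_R}(g)=1_{E_L}(xgx^{-1})$ for almost every $(x,g)$. So $E_L$, $E_R$ and $E_1:=E_L\cap E_R$ all agree, up to null sets, with one conjugation-invariant set.

Distinct polynomials in $\R/\Q$ agree at only finitely many points. So by recurrence, along almost every orbit, any two of the polynomials in a splitting are equal everywhere or nowhere. The number of distinct elements of $\bar V(x)$ is thus invariant, and is almost everywhere a constant $m$. Enumerating them identifies $\{(x,\bar z):\bar z\in\bar V(x)\}$ with $\tilde X$. Following the polynomials defines jointly measurable lifts $\tL_h,\tR_g$ for $g,h\in E_1$. They obey (ii), and they commute by Lemma \ref{split}.

Next we arrange (iii). Let $\mu$ be the probability measure on $\tilde X$. Projecting to $G$ and using \eqref{M}, we see that any sets $A,A'\subset\tilde X$ obey
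\begin{equation}\label{ac}
\mu(A\cap\tL_h^{-j}A')\le m^2\mu(A)\mu(A')
\end{equation}
for almost every $h\in E_1$, and likewise for $\tR_g$. Consider the quadratic forms
$$ Q_j(F):=\sum_{F'}\int_{E_1}|\langle\tL_h^jF,F'\rangle|^2\,d\nu(h), $$
where $F'$ runs over an orthonormal basis. Applying \eqref{ac} to finite partitions shows that $Q_j$ has trace at most $m^2$. It is invariant under every $\tR_g$.

Let $\cF$ be the $\sigma$-algebra generated by the eigenvectors of all the $Q_j$ with non-zero eigenvalue. It is separable and invariant under every $\tR_g$. For almost every $g$, the analogue of \eqref{ac} holds for all $A,A'\in\cF$. Taking $A'=\tR_gA$ shows that $\cF$ is finite, with at most $m^2$ atoms. If $F$ is orthogonal to $\cF$, then $\langle\tL_h^jF,F'\rangle=0$ for almost every $h$.

Exchanging the sides gives a finite algebra $\cF'$ with the symmetric properties. Each $A\in\cF$ is fixed by $\tR_g^j$ for $j=(m^2)!$. So $1_A-\E(1_A|\cF')$ is orthogonal to $1_A$, that is, $A\in\cF'$. By symmetry $\cF=\cF'$. Replace all the lifts by their $(m^2)!$-th powers, adjusting $d$, and replace $\tilde X$ by one atom of $\cF$. By \eqref{M} the atom has a constant number of points over each $x$, which we again call $m$. Now (iii) holds.

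Let $\xi(x,\bar z)$ be the sum of the elements of $V(x)$ that reduce to $\bar z$. It is polynomial along $\tR_g$ for $g\in E_0\cap E_1$. Modulo $\Q$ it equals $c\bar z$, where the multiplicity $c$ is invariant under the lifts and hence constant. So $\xi$ is non-constant, and modulo $\Q$ it separates the points over almost every $x$.

For $h\in E_1$, the function $(1-\tL_h)^{t+1}\xi$ takes values in $\Q/\Z$ and is polynomial along those $\tR_g$. By Lemma \ref{gap} it is constant. Put $r:=t+2$. Then $(1-\tL_h)^r\xi=0$, and by (ii) also $(1-\tR_g)^r\xi=0$ for almost every $g\in E_1$.

Finally, replace $E_1$, the lifts and $\xi$ by internal objects agreeing with them almost everywhere. The internal $L^1$ norms of the last two differences have infinitesimal mean over $E_1$. By Markov's inequality, both are infinitesimal throughout an internal subset $E$ of the same Loeb measure. This gives (iv), and (ii) and (iii) persist. For all $g,h\in E$, both lifts follow polynomials in the set of values of $\xi$ modulo $\Q$. So Lemma \ref{split} gives (i).
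\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof-sec}

Keep the notation of Proposition \ref{cover}. In this section $\E_g$ and $\E_h$ denote averages over $E$. Define the \emph{defect} of $\eta:\tilde X\to\T$ to be
$$ \sup_{h\in E}\ \inf_{c\in\T}\int\|(1-\tL_h)^r\eta-c\|. $$
Let $\cP$ be the group of measurable functions of defect zero, and let $\cN$ be its quotient by the constants. By (i), each $\tR_g$ acts on $\cN$. By Lemma \ref{gap}, each $\eta\in\cP$ is constant or uniformly distributed. So distinct elements of $\cN$ are at distance $1/4$, in the $L^1$ metric modulo constants.

\begin{lemma}[Self-correction]\label{correct}
If an internal function $\eta$ has sufficiently small defect $\eps>0$, then it is within $O_r(\eps)$ in $L^1$ of an element of $\cP$.
\end{lemma}

\begin{proof}
Put $t_h:=(1-\tL_h)^r\eta-c_h$, where the $c_h$ are chosen internally so that $\int\|t_h\|=O(\eps)$. Put $s_g:=(1-\tR_g)^{r+1}\eta$. By (ii), $s_g=(1-\tL_h)t_h$ at almost every point, with $h=xgx^{-1}$. So $\E_g\int\|s_g\|=O(\eps)$. By (i),
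\begin{equation}\label{grid}
(1-\tL_h)^rs_g=(1-\tR_g)^{r+1}t_h.
\end{equation}
By (iii), $\E_g\tR_g^jF=\int F$ almost everywhere for $j\ge1$, and likewise for $\tL_h$. Apply this to $F=\|t_h\|$. For each $h\in E$ we get
\begin{equation}\label{near}
\E_g\|(1-\tL_h)^rs_g-t_h\|=O(\eps)\quad\text{almost everywhere.}
\end{equation}
Average over $h$, and apply the same fact to $F=\E_g\|s_g\|$. This gives $\E_g\E_h\|s_g-t_h\|=O(\eps)$ almost everywhere. So there is a measurable $\sigma$ with $\E_g\|s_g-\sigma\|=O(\eps)$ almost everywhere, and $\int\|\sigma\|=O(\eps)$. By \eqref{near}, after replacing $\eta$ by $\eta-\sigma$, every $t_h$ is $O(\eps)$ in $L^\infty$. So is almost every $s_g$.

We may now regard $s_g$ and $t_h$ as small real-valued functions, and \eqref{grid} holds in $\R$. Averaging it over $g$ gives $(1-\tL_h)^r\E_gs_g=t_h-\int t_h$. Hence $\eta-\E_gs_g\in\cP$.
\end{proof}

Fix a small standard $\eps$, and consider the internal functions whose internal defect is at most $\eps$. Each is within $1/100$ of a unique element of $\cN$, and every element of $\cN$ arises. So being within $1/10$ modulo constants is an internal equivalence relation on these functions, and its classes are the elements of $\cN$. Addition and the action of the $\tR_g$ are internal for the same reason. Thus \emph{$\cN$ is an ultraproduct of finite abelian groups}, and we may use finite group theory on it. Choosing a function of nearly minimal defect in each class gives internal representatives of infinitesimal defect.

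We next relate the action on $\cN$ to $G$. For $\eta,\eta'\in\cP$ and $y\in G$, the multiset
$$ \{\eta'(x,i)-\eta(xy,j):i,j\in[m]\} $$
splits along $x\mapsto h^dx$. Write $\eta'\approx R_y\eta$ if its intensity has an atom. By Lemma \ref{gap}, either some atom has mass at least $1$, or the intensity is $m^2$ times Lebesgue measure. So this relation is internal on $\cN\times\cN\times G$.

Suppose that $c$ is an atom. The set of $(x,i)$ with $\eta'(x,i)-c\in\{\eta(xy,j)\}_j$ has positive measure. As in Step 5 of Theorem \ref{ergo}, for each $h\in E$ it contains a set of positive measure invariant under a power of $\tL_h$. By (iii) it is conull. The same argument applies to $\eta$. Therefore $\eta'\approx R_y\eta$ holds exactly when, for some constant $c$,
$$ \{\eta'(x,i)\}_i=\{\eta(xy,j)\}_j+c\quad\text{as sets, for almost every }x. $$
In particular these relations can be composed, and $\tR_g\eta\approx R_{g^d}\eta$. For given $\eta$, at most $m$ elements $\eta'$ of $\cN$ satisfy $\eta'\approx R_1\eta$. This is because, once normalised to have $c=0$, distinct ones differ almost everywhere.

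Let $\Gamma\le\operatorname{Aut}(\cN)\times G$ be the internal subgroup generated by the pairs $(\tR_g,g^d)$ with $g\in E$. By internal induction, each $(\gamma,y)\in\Gamma$ satisfies $\gamma\eta\approx R_y\eta$ for all $\eta$. The projection $\Gamma\to G$ is onto, since otherwise the indicator of its image would contradict Lemma \ref{two}. Its kernel $K$ has orbits of size at most $m$ on $\cN$, and hence on every subquotient.

We claim that some composition factor $W$ of the $\Gamma$-module $\cN$ contains an element $w$ with $\Gamma w\ne Kw$. Suppose not. Then $\Gamma$ has orbits of size at most $m$ on all the composition factors. The automorphisms acting trivially on all of them form a nilpotent group. So each composition factor of the image of $\Gamma$ in $\operatorname{Aut}(\cN)$ is abelian or has order at most $m!$. By Lemma \ref{two}, $G$ has no simple quotient of this kind. Hence the kernel of the action on $\cN$ maps onto $G$, and $\Gamma\xi=K\xi$ has at most $m$ elements. Then $e^{2\pi i\xi}$ is an eigenvector of $\tR_g^{m!}$ for every $g\in E$. This contradicts (iii), since $\xi$ is not constant.

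The group $W$ is a vector space over some $\F_p$. Consider
$$ \prod_{u\in Kw}(Y-u)\in\operatorname{Sym}(W)[Y]. $$
It is fixed by $K$. By unique factorisation it is not fixed by $\Gamma$. Its $\Gamma$-translates therefore span a non-trivial representation of $G$. As $G$ is perfect, this has a non-trivial irreducible composition factor $\pi$.

By (ii), each $\eta\in\cN$ is killed by $(1-\tR_g)^{r+1}$ for almost every $g\in E$. By averaging, for almost every $g\in E$ this endomorphism kills more than half of $\cN$, and hence all of it. For such $g$, the operator $(1-\tR_g)^{mr+1}$ kills $\operatorname{Sym}^jW$ for $j\le m$. So $(\pi(g)^d-1)^{mr+1}=0$ on a set of positive $\nu$-measure. This contradicts (Q2), and completes the proofs of Theorem \ref{unif} and Theorem \ref{main}(i). \qed

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $G$ be finite, and suppose that $\mix_k(G,\nu)\le\eps$. Let $\pi$ be a non-trivial irreducible unitary representation of dimension $e$, with character $\chi$. For unit vectors $u,v$ put $f(x):=\sqrt e\langle\pi(x)u,v\rangle$. This has mean zero, and $\langle R_{g^n}f,f\rangle=\langle\pi(g^n)u,u\rangle$.

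By averaging over $v$, we can choose $v$ with $\|f\|_4^4\le2$. Truncating $f$ at height $\eps^{-1/3}$ gives $\E_g|\langle\pi(g^n)u,u\rangle|=O(\eps^{1/3})$ for $1\le n<k$. Averaging over $u$ gives $\E_g|\chi(g^n)|=O(\eps^{1/3}\chi(1))$. So (Q1) holds with as large a parameter as we please. By Lemma \ref{two}, $G$ is then as quasirandom as we please.

Now let $\pi$ be a non-trivial irreducible representation on a finite vector space $W$ of characteristic $p$, and let $0\ne w\in W$. For an $\F_p$-linear form $\ell$ on $W$, put
$$ f_j(x):=\exp\Big(\frac{2\pi i}p(-1)^j\binom Dj\ell(\pi(x)w)\Big),\qquad0\le j\le D. $$
The average of $\E_x\prod_jf_j(xg^{nj})$ over $\ell$ is the indicator of the event $(1-\pi(g)^n)^Dw=0$. The average of $|\E f_0|^2$ is $1/|Gw|$. If $k>D^2$, the probability in (Q2) is thus at most $\eps+|Gw|^{-1/2}$. The orbit $Gw$ is large because $G$ is quasirandom.
\end{proof}

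\section{Specific quasirandom pairs}\label{specific}

\begin{proof}[Proof of Corollary \ref{alt}]
If a positive proportion of the points lie in cycles of length at most $l$, then (Q1) fails for $n=l!$ and the character of degree $N-1$.

Suppose that this happens for no $l$, and fix $n$. Then $g^n$ has $o(N)$ fixed points. M\"uller and Schlage-Puchta \cite{msp} proved that, for large $N$, an irreducible character $\psi$ of $S_N$ obeys
$$ |\psi(\sigma)|\le\psi(1)^{1-\log(N/f)/(32\log N)} $$
when $\sigma$ has at most $f$ fixed points, $f\ge1$. Hence $\E_\nu\psi(g^n)=o(\psi(1))$, uniformly over the non-trivial irreducible characters $\psi$ of $A_N$. Applying this to the constituents of $\chi\bar\chi$ gives (Q1).

For (Q2), fix $D$, put $h:=g^n$, and let $\pi$ be non-trivial of characteristic $p$. Extend scalars to an algebraically closed field. Since $h$ has a long cycle, there is a set $B_0$ of four points whose images $B_j:=h^jB_0$, for $|j|\le D$, are disjoint. Add further disjoint blocks of four points, up to a total of $4(2D+1)$. On each block place a copy of $H$, compatibly with $h$. Here $H$ is the Klein four-group if $p\ne2$, and is cyclic of order three if $p=2$.

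The product of these copies acts diagonalisably and non-trivially. Its set of weights is invariant under permutations of the blocks and under automorphisms of each copy of $H$. So there is a weight that equals one character of $H$ on all the $B_j$ with $0<|j|\le D$, and a different character on $B_0$. Let $v$ be a vector of this weight. Then $v,hv,\dots,h^Dv$ have distinct weights on the blocks $B_0,\dots,B_D$. They are linearly independent, so $(\pi(h)-1)^D\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lie}]
If the semisimple part has bounded order $n$ along a subsequence, then $g^n$ is unipotent. The group has a non-trivial irreducible representation of bounded dimension in its defining characteristic, so (Q2) fails.

Otherwise the field size $q$ tends to infinity. Gluck's bound \cite{gluck} states that $|\chi(u)|=O(q^{-1/2}\chi(1))$ for $u\ne1$ and $\chi\ne1$, and this gives (Q1). Suppose that $u:=g^n$ satisfies $(\pi(u)-1)^D=0$, with $n,D$ fixed. In the defining characteristic this makes $u$ unipotent, which is impossible.

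In any other characteristic, $\dim\pi\ge|G|^c$ by Landazuri and Seitz \cite{ls}. Gill, Pyber, Short and Szab\'o \cite{gpss} proved that $G$ is a product of at most $C\log|G|/\log|A|$ conjugates of any subset $A$ with $|A|\ge2$. Here $c,C>0$ depend only on the rank. Take $A=\langle u\rangle$. The span of $\pi(A)$ has dimension at most $D$, so $\dim\pi\le D^{C\log|G|/\log|A|}$. Thus $u$ has bounded order, which is again impossible.
\end{proof}

For Corollary \ref{haar} we first verify (Q1).

\begin{proposition}\label{power}
Fix $n\ge1$. If $G$ is $D$-quasirandom and $\chi\ne1$ is irreducible, then $\E_{g\in G}|\chi(g^n)|=o(\chi(1))$ as $D\to\infty$, uniformly in $G$ and $\chi$.
\end{proposition}

\begin{proof}
Larsen, Shalev and Tiep \cite[Theorem 6]{lst} proved that, in a large simple group, the value of a fixed non-trivial word almost surely obeys $|\chi|\le\chi(1)^{1/2}$ for all irreducible $\chi$. So the claim holds for simple groups, with some bound $\eta\chi(1)$, where $\eta=\eta(D)\to0$.

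In general, put $x:=g^n$ and $\tau(x):=|\chi(x)|/\chi(1)$. Write $\fpr(x)$ for the proportion of points fixed by $x$ in an action. Since $G$ is perfect, every non-trivial transitive action has degree greater than $D$. Pass to a quotient on which $\chi$ is faithful. Let $Z$ be its centre, and let $N/Z$ be a minimal normal subgroup of $G/Z$. There are four cases.
\begin{itemize}
\item[(a)] The restriction $\chi|_N$ is not homogeneous. Then $\chi$ is induced from a subgroup of index $r\ge2$, and $\tau(x)\le\fpr(x)$ on its cosets. If $N/Z$ is non-abelian, then the constituents of $\chi|_N$ are non-linear, so $r\le\chi(1)/2$.
\item[(b)] It is homogeneous, and $U:=N/Z$ is abelian. Then $\chi$ vanishes on $N\setminus Z$. Averaging the matrix of $x$ over conjugation by $N$ gives
$$ \tau(x)^2\le\E_{y\in N}\chi([x,y])/\chi(1)\le|C_U(x)|/|U|. $$
By Gr\"un's lemma $G/Z$ has trivial centre, so $G$ fixes no point of $U\setminus\{1\}$.
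\item[(c)] It is homogeneous, and $N/Z$ is a product of $r\ge2$ non-abelian simple groups. The representation space has the form $U_1\otimes\dots\otimes U_r\otimes U'$, with $\dim U_i\ge2$, and $x$ permutes the $U_i$ as it permutes the simple factors. If it moves $j$ of them, then $\tau(x)\le2^{-j/2}\le\fpr(x)+2^{-r/2}$ by convexity, for the action on $r$ points. Again $r\le\chi(1)/2$.
\item[(d)] As in (c), but with $r=1$. Then $\tau(x)^2$ is at most the normalised character of $\operatorname{End}U_1$. By Schreier's conjecture, $G$ acts on this space through a simple quotient. The trivial character occurs once, so $\E\tau^2\le\eta+1/D$.
\end{itemize}
It therefore suffices to bound $\beta(l)$, the maximum of $\E\fpr(x)$ over transitive actions of degree between $2$ and $l$. We prove by induction that
$$ \beta(l)\le\frac1D+\Big(\eta+\frac1D\Big)^{1/2}+\sum_{D<i\le l}\Big(\frac{12}{i^2}+\frac{1_{i\text{ is a perfect power}}}i\Big). $$
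The right-hand side is $o(1)$. Passing to blocks can only increase $\fpr$, so consider a primitive action of degree $l$, which we may take to be faithful.

If there is an abelian minimal normal subgroup $U$, then $l=|U|$ is a perfect power. Also $\fpr(x)\le|C_U(x)|/|U|$, whose mean is at most $1/l+\beta(l-1)$.

Otherwise, each non-trivial constituent $\chi$ of the permutation character is faithful, has degree less than $l$, and falls under (a), (c) or (d) with $N$ non-abelian. Moreover $\E\fpr(x)\le1/l+\max_\chi\E\tau$. Case (d) is acceptable. Cases (a) and (c) give at most $\beta(r)+3/r$ with $r\le l/2$, and $3/r\le\sum_{r<i\le2r}12/i^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{haar}]
It remains to verify (Q2). Fix $n$ and $K$, and let $D$ be large. Suppose that $\pi$ is a non-trivial irreducible representation of characteristic $p$, and that $E:=\{g:(\pi(g)^n-1)^K=0\}$ has density at least $1/K$. Put $J:=2nK^3$.

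If $p\le J$, then $\pi(g)^{np^K}=1$ on $E$. This contradicts Proposition \ref{power} for the group $\pi(G)$. So $p>J$.

For $u\in E$, the matrix $\pi(u)^{nj}$ is a polynomial in $j$ of degree less than $K$. So $(\pi(gu^{nj})^n-1)^K$ is a polynomial in $j$ of degree less than $nK^2$. If $g\notin E$, this polynomial is non-zero, and at most $J/2K$ of the values $j\in[J]$ have $gu^{nj}\in E$. Let $B:=G\setminus E$ have density $b$. By Lemma \ref{two} and Proposition \ref{power},
$$ \Big(1-\frac1{2K}\Big)b\le\E_{j\in[J]}\E_{u\in E}\langle1_B,R_{u^{nj}}1_B\rangle\le b^2+o(b). $$
Since $b\le1-1/K$, this forces $b=0$.

Hence every element of $\pi(G)$, and of any simple quotient of it, has order dividing $n$ times a power of $p$. By the classification, a large simple group has a large section of the form $A_N$, $PSL_2(q)$ or ${}^2B_2(q)$. Each of these contains two elements of coprime orders greater than $n$. One of the two orders is prime to $p$, which is a contradiction.
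\end{proof}

\end{document}
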